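\documentclass[letterpaper, DIV=11]{scrartcl}

\usepackage{amssymb, amsthm, mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage[numbers,sort&compress]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

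\begin{document}
\title{\raggedright Quantum diffusion at arbitrary disorder for random operators with power-law hopping}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\minisec{Abstract} We prove quantum diffusion, with no smallness assumption, for a class of time-independent random operators on $\zz^d$, $d\ge3$. They consist of an Anderson Hamiltonian whose potential has a Cauchy component, together with Gaussian hopping whose variances are of order $|x-y|^{-d-\alpha}$. For every $2<\alpha<d$ and every disorder strength, the Kubo conductivity exists and is finite and positive at all energies. The mean square displacement is asymptotically linear in time, and the rescaled position distribution of any wave packet converges in probability to a mixture of Gaussians. The proof extracts an ultrametric ensemble from the hopping and shows that it acts on the Green function like a tree of resistors.
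\bigskip

\section{Introduction}

In a disordered metal, a quantum particle is expected to diffuse. Its mean square displacement should grow linearly for all times, and its position should obey a central limit theorem. For the Anderson model this is the third problem on Simon's list~\cite{Simon}. Diffusion has been derived at weak coupling up to times slightly beyond the kinetic scale~\cite{ESY,BDH,Fu}, for band matrices up to times polynomial in the band width~\cite{EK,YY,DYYY}, and for all times when the potential fluctuates in time~\cite{KS}. Each of the results for static disorder in this list needs a small parameter, and that parameter limits the time horizon. The recent preprint~\cite{OAI} on absolutely continuous spectrum at weak disorder leaves the diffusion problem open.

Long-range hopping offers a metallic phase that needs no small parameter. According to Anderson and Levitov~\cite{Anderson,Levitov}, hopping amplitudes that decay more slowly than $|x-y|^{-d}$ should prevent localization however strong the potential is. The standard models are the power-law random band matrices~\cite{MFDQS} and their hierarchical version, the ultrametric ensemble~\cite{FOR}. Fan, Yang and Yin~\cite{FYY} proved lower bounds on localization lengths for the former, in one dimension and at large band width. For the latter, von Soosten and Warzel~\cite{vSW} proved continuity of the bulk spectral measures in half of the predicted parameter range, and deduced a decay rate for time-averaged return probabilities. In this paper we start from their method and determine the long-time dynamics of a translation invariant model.

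We consider the operator
\begin{equation}\label{eq:H}
H=H^\circ+V,\qquad H^\circ=T+Q+W
\end{equation}
on $\ell^2(\zz^d)$, whose four terms are independent and have the following form.
\begin{itemize}
\item $T$ is a deterministic, real symmetric, translation invariant operator of finite range, for example the lattice Laplacian or zero.
\item $Q$ is a bounded i.i.d.\ potential with arbitrary law, possibly zero.
\item $V$ is an i.i.d.\ Cauchy potential with density $\lambda/(\pi(v^2+\lambda^2))$ for some $\lambda>0$.
\item $W$ is real symmetric with centered Gaussian entries, independent up to symmetry, and
\end{itemize}
\begin{equation}\label{eq:S}
\ee W_{xy}^2=(1+\delta_{xy})S(x-y),\qquad S(x)=S(-x)\asymp(1+|x|)^{-d-\alpha}.
\end{equation}
Throughout the paper we assume
\[2<\alpha<d,\]
so that $d\ge3$. Both restrictions are natural. For $\alpha\le2$ the second moment of $S$ is infinite. For $\alpha>d$ the amplitudes satisfy the summability condition of the fractional moment method~\cite{AM}, and strong disorder is expected to localize. Nothing is assumed about the size of any term in~\eqref{eq:H}. In particular, $H$ may be an Anderson model deep in its localized phase to which arbitrarily small terms $V$ and $W$ have been added.

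The operator $H$ is almost surely essentially self-adjoint on finitely supported functions (see Section~\ref{sec:local}). We write $G(z)=(H-z)^{-1}$. By Lloyd's identity~\cite{Lloyd},
\begin{equation}\label{eq:m}
m(z):=\ee G_{00}(z)=\ee\langle\delta_0,(H^\circ-z-i\lambda)^{-1}\delta_0\rangle ,
\end{equation}
so the density of states $\rho(E)=\pi^{-1}\im m(E)$ is smooth and strictly positive on $\rr$. Our first result identifies the diffusion matrix and the diffusion pole of the two-point function.

\begin{theorem}\label{thm:pole}
There are $c>0$ and a continuous map $E\mapsto D(E)$ from $\rr$ to the positive definite $d\times d$ matrices such that, as $\eta\downarrow0$,
\begin{align}
\eta^2\sum_x(k\cdot x)^2\,\ee|G_{0x}(E+i\eta)|^2&=\pi\rho(E)\;k\cdot D(E)k\;\big(1+\oh(\eta^c)\big),\label{eq:kubo}\\
\sum_xe^{ik\cdot x}\,\ee|G_{0x}(E+i\eta)|^2&=\frac{2\pi\rho(E)}{2\eta+k\cdot D(E)k}\;\big(1+\oh(\eta^c)\big).\label{eq:pole}
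\end{align}
The errors are uniform for $E$ in compact sets and $|k|^2\le\Lambda\eta$, for any fixed $\Lambda$.
\end{theorem}

Up to normalization, the left side of~\eqref{eq:kubo} is the Kubo--Greenwood conductivity at Fermi energy $E$. The theorem thus says that $H$ is a normal conductor at every energy and that the Einstein relation holds. Our second result is the linear growth asked for in~\cite{Simon}. It involves neither a time average nor an energy cutoff.

\begin{theorem}\label{thm:msd}
For every $k\in\rr^d\setminus\{0\}$,
\[\lim_{t\to\infty}\frac1t\,\ee\sum_x(k\cdot x)^2\,\big|\langle\delta_x,e^{-itH}\delta_0\rangle\big|^2=2\int k\cdot D(E)k\;\rho(E)\,dE\ \in(0,\infty).\]
\end{theorem}

The third result is a central limit theorem in which the disorder is not averaged. Let $\mathcal N_E$ be the centered Gaussian measure on $\rr^d$ with covariance $2D(E)$.

\begin{theorem}\label{thm:clt}
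Let $\psi\in\ell^2(\zz^d)$ be a unit vector and let $\mu_\psi$ be its spectral measure for $H$. For every bounded continuous $g:\rr^d\to\rr$,
\[\sum_xg\Big(\frac x{\sqrt t}\Big)\big|\langle\delta_x,e^{-itH}\psi\rangle\big|^2\;\longrightarrow\;\int\!\!\int g(\xi)\,\mathcal N_E(d\xi)\,\mu_\psi(dE)\]
in probability as $t\to\infty$.
\end{theorem}

Each energy component of the wave packet therefore spreads according to a heat equation with deterministic coefficients. The realization of the disorder enters the limit only through the energy distribution of the initial state.

The proofs rest on the observation that $W$ contains an ultrametric ensemble. Its $r$-th layer is a direct sum of Gaussian orthogonal ensembles on dyadic cubes of volume $N_r=2^{dr}$, with total variance $t_r\asymp N_r^{-\alpha/d}$ per row. We switch the layers on by Dyson Brownian motion and move the spectral parameter along a characteristic, as in~\cite{vSW,vSW2}. The object we follow is the graph Laplacian $\cL$ with conductances $\eta^2|G_{xy}|^2$. If $P$ denotes averaging over the current cubes, then
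\[\frac{d}{dt}\cL\approx-\eta^{-2}\cL P\cL,\qquad\text{or formally}\qquad\frac d{dt}\cL^{-1}\approx\eta^{-2}P .\]
Each layer therefore adds resistors in series. The network at a small value of $\eta$ is close to the network at a much larger value $\sigma$, attached to a deterministic tree of resistors. All errors are relative to the Dirichlet energy, so they are not amplified as $\eta$ decreases. The combined network obeys a maximum principle, and this bounds its fluctuations by $\sigma^{-C}/(N\eta)$, where $N$ is the volume of the largest cubes. As a result, the conductivity changes only by a factor $1+\oh(\eta^c)$ when $\eta$ is halved, and these errors are summable.

Several ideas come from earlier work. The ladder approximation of $|G_{xy}|^2$ and its dynamical derivation go back to~\cite{EKYY,YY}. The Laplacian defined by the Ward identity, and the transport of its inverse form along a random evolution, are central in~\cite{OAI}. The use of a variance inequality to control correctors is taken from stochastic homogenization~\cite{GO}. The local law in~\cite{vSW} relies on concentration at $\eta\gg N^{-1/2}$. Here that would require $\alpha<d/2$ and hence $d\ge5$. We reach $\eta\gg N^{-1}$, and with it three dimensions, by revealing the Cauchy potential continuously in time. A Brownian interpolation of the Lloyd model appears in~\cite{Sabot}.

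The theorems do not cover the nearest-neighbor Anderson model, because the long-range term is essential to the argument. We expect the Cauchy component to be dispensable, but we do not prove this. The endpoint $\alpha=d$ is not treated.

Section~\ref{sec:local} contains the bounds that come from the Cauchy law. Section~\ref{sec:dbm} compares the Green function with a resistor network, and Section~\ref{sec:network} analyzes that network. Section~\ref{sec:green} iterates the resulting estimate, and Section~\ref{sec:proof} deduces the main results.

\section{Local Bounds for Cauchy Potentials}\label{sec:local}

We work on tori $\TT=(\zz/2^j\zz)^d$ with $T$ and $S$ periodized, and let $j\to\infty$ at the end of each estimate. Functions are identified with multiplication operators, and $\chi_k(x)=e^{ik\cdot x}$, where $k\in2\pi2^{-j}\zz^d$ on the torus. The symbol $\|\cdot\|$ denotes the $\ell^2$ norm or the operator norm. We write
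\[\EE=|\TT|^{-1}\ee,\qquad\|X\|_p=\big(\EE\tr|X|^p\big)^{1/p}.\]
These norms satisfy H\"older's inequality. Constants $C$ never depend on $j$. Exponents $c>0$ depend only on $d$ and $\alpha$. Both may change from line to line.

If $\xi_e$ are independent standard Gaussians and $A_e$ are Hermitian, the noncommutative Khintchine inequality~\cite[Sec.~9.8]{Pisier} gives $\|\sum\xi_eA_e\|_p\le C_p\|\sum A_e^2\|^{1/2}$. Put $J_k=\chi_k^*H\chi_k-H$ and $\delta=\min\{1,(\alpha-2)/2\}$. Then
\begin{equation}\label{eq:moments}
\|H^\circ\|_p\le C_p,\qquad\|J_k\|_4\le C|k|,\qquad\|J_k+J_{-k}\|_2^2\le C|k|^{2+\delta}.
\end{equation}
The resolvent at $z=E+i\eta$ is a symmetric matrix and satisfies the Ward identity $G^*G=GG^*=\eta^{-1}\im G$. From $[G,u]=-G[H,u]G$ and the resolvent identity we get
\begin{equation}\label{eq:lip}
\|[G(z'),u]\|_\HS\le\Big(1+\frac{|z-z'|}{\im z'}\Big)^2\|[G(z),u]\|_\HS .
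\end{equation}

On $\zz^d$ we set $\|X\|_2^2=\ee\|X\delta_0\|^2$ whenever $\ee|X_{xy}|^2$ depends only on $x-y$, in which case $\|X^*\|_2=\|X\|_2$. To prove essential self-adjointness, let $\Pi$ project onto $\ker(H^*-i)$. Let $H'$ be the self-adjoint operator obtained by deleting the entries of $H^\circ$ with $|x-y|>R$ or $|H^\circ_{xy}|>R$. Entrywise $(H'-i)\Pi=(H'-H)\Pi$, so
\[\|\Pi\|_2\le\|(H'-i)\Pi\|_2\le\|H'-H\|_2\to0\qquad(R\to\infty).\]
Thus $\Pi=0$, which suffices because $H$ is real. Under the obvious coupling, the torus operators converge to $H$ in probability on finitely supported vectors, and hence in the strong resolvent sense. Inequalities for expectations involving $G_{xy}$ and $(G^*\chi_kG)_{xy}$ therefore pass to $\zz^d$, first for dyadic $k/2\pi$ and then by continuity for all $k$.

Now write $V=V(\lambda)$, where the $V_x(t)$ are independent Cauchy processes with L\'evy measure $dv/(\pi v^2)$. Averaging a bounded analytic function on the lower half-plane against a Cauchy law of scale $s$ evaluates it at $-is$. Hence
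\[G^t=\big(H^\circ+V(t)-z-i(\lambda-t)\big)^{-1},\qquad0\le t\le\lambda,\]
is a bounded, purely discontinuous martingale that ends at $G(z)$. Its spectral parameter has imaginary part $\eta^t=\eta+\lambda-t$. In particular $\ee\im G_{xx}\le1/\lambda$. A jump of size $v$ at the site $a$ changes $G^t$ by $-\vartheta\,\psi_a\psi_a^T$, where $\psi_a=G^t\delta_a$ and $\vartheta=v/(1+vG^t_{aa})$. Direct calculation gives
\begin{equation}\label{eq:jump}
|\vartheta|\le\frac1{\im G^t_{aa}},\qquad\int|\vartheta|^2\frac{dv}{\pi v^2}=\frac1{\im G^t_{aa}},\qquad\|\psi_a\|^2=\frac{\im G^t_{aa}}{\eta^t}.
\end{equation}

\begin{lemma}\label{lem:conc}
Let $B\subset\TT$ have $N$ sites, let $N^{-1}\le\eta\le1$, and put $X=N^{-1}\tr1_BG(z)$. Then for all $p\ge2$,
\[\big(\ee|X-\ee X|^p\big)^{1/p}\le C_p(N\eta)^{-1/2}.\]
This remains true if the variances of $W$ are decreased in any way.
\end{lemma}

\begin{proof}
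Let $X_t=N^{-1}\tr1_BG^t$ and $X^*=\sup_t|X_t-X_0|\le2/\eta$. A jump at $a$ has modulus at most $|\vartheta|\,\|1_B\psi_a\|^2/N\le1/(N\eta)$. By~\eqref{eq:jump}, the predictable quadratic variation satisfies
\[\frac{d\langle X\rangle}{dt}\le\sum_a\frac{\|1_B\psi_a\|^4}{N^2\im G^t_{aa}}\le\frac{1}{N^2\eta^t}\sum_a\|1_B\psi_a\|^2=\frac{\im X_t}{N(\eta^t)^2}.\]
Since $|X_0|\le1/\lambda$, we obtain $\langle X\rangle_\lambda\le(\lambda^{-1}+X^*)/(N\eta)$. The Burkholder--Rosenthal inequality~\cite{Burkholder,LLP} bounds $\|X^*\|_{L^p}$ by $C_p$ times the $L^p$ norms of $\langle X\rangle_\lambda^{1/2}$ and of the largest jump. So $y=\|X^*\|_{L^p}$ satisfies $y\le C_p\sqrt{(1+y)/(N\eta)}$, and $y\le C_p(N\eta)^{-1/2}$.

It remains to control $X_0$, for which $\|G^0\|\le1/\lambda$. Changing $Q_a$ changes $X_0$ by at most $\Delta_a=C\|1_BG^0\delta_a\|^2/N$, and $\sum_a\Delta_a^2\le C/N$. As a function of the standard Gaussians defining $W$, the variable $X_0$ has Lipschitz constant at most $C\|G^01_BG^0\|_\HS/N\le CN^{-1/2}$. Each of these bounds implies sub-Gaussian concentration with variance $C/N$ in the corresponding variables~\cite[Thms.~6.7 and 5.6]{BLM}.
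\end{proof}

The quantities to be computed are
\begin{align*}
\Phi_\eta(k)&=\frac{\eta^2}2\|[G,\chi_k]\|_2^2=\eta^2\sum_x(1-\cos k\cdot x)\,\ee|G_{0x}|^2,\\
\Sigma_\eta(k)&=\lim_{h\to0}\frac{\Phi_\eta(hk)}{h^2}=\frac{\eta^2}2\sum_x(k\cdot x)^2\,\ee|G_{0x}|^2 ,
\end{align*}
where $G=G(E+i\eta)$. The second one is defined on $\zz^d$ only.

\begin{lemma}\label{lem:apriori}
On $\zz^d$, for $E\in\rr$, $0<\eta\le1$ and $|k|\le1$,
\[\im m(E+i\eta)\le\frac C{1+E^2},\qquad\Sigma_\eta(k)\le\frac{C|k|^2}{1+E^2},\qquad0\le\Sigma_\eta(k)-\Phi_\eta(k)\le C\eta^{-4}|k|^{2+\delta}.\]
\end{lemma}

\begin{proof}
The identity $(z+i\lambda)G^0=H^\circ G^0-1$ and~\eqref{eq:moments} give $\|G^0\|_4\le C/(1+|E|)$, which implies the first bound. For the second, consider the martingale $K^t=[G^t,\chi_k]$. A variance is at most the second moment about any point, so
\[\|[\psi_a\psi_a^T,\chi_k]\|_\HS^2=\sum_{x,y}|\psi_a(x)|^2|\psi_a(y)|^2|\chi_k(x)-\chi_k(y)|^2\le2\|\psi_a\|^2\|K^t\delta_a\|^2 .\]
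By~\eqref{eq:jump}, $\frac d{dt}\|K^t\|_2^2\le2\|K^t\|_2^2/\eta^t$. Hence $\eta^t\|K^t\|_2$ is nonincreasing and
\[2\Phi_\eta(k)\le(\eta+\lambda)^2\|G^0\chi_kJ_kG^0\|_2^2\le\|J_k\|_4^2\|G^0\|_4^2\le C|k|^2/(1+E^2).\]
For the third bound, let $G_k=\chi_k^*G\chi_k=G-GJ_kG+GJ_kG_kJ_kG$. Then
\[0\le4\Phi_\eta(k)-\Phi_\eta(2k)=\frac{\eta^2}2\|G_k+G_{-k}-2G\|_2^2\le C\eta^{-4}|k|^{2+\delta}\]
by~\eqref{eq:moments}. Apply this to $k/2,k/4,\dots$ and sum the telescoping series.
\end{proof}

\section{Dyson Brownian Motion and Resistor Networks}\label{sec:dbm}

Fix a compact interval $I$ and a number $\Lambda\ge2$. From now on, constants $C$ may depend on both. Let $\theta>0$ be small, and let
\[E\in I,\qquad\theta/\Lambda\le\eta\le\theta,\qquad m=m(E),\qquad\varrho=\im m=\pi\rho(E)\asymp1 .\]
Here $m$ is the infinite-volume quantity~\eqref{eq:m}. The torus is taken large depending on $\theta$. We write $\oh(\theta^\infty)$ for a quantity that is bounded by $C_p\theta^p$ for every $p$.

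An \emph{$r$-block} is a dyadic cube of side $L_r=2^r$ and volume $N_r=L_r^d$. Let $P_r$ be the orthogonal projection onto the functions that are constant on $r$-blocks. Put $t_r=c_0L_r^{-\alpha}$. By~\eqref{eq:S} we can choose $c_0>0$ so small that, for all $x$ and $y$, the sum of $t_r/N_r$ over the levels at which $x$ and $y$ share a block is at most $S(x-y)/2$. Set
\[\kappa=\frac{d-\alpha}{d+\alpha},\qquad\sigma=\theta^{\kappa/(100d)},\]
and choose levels $n_0<n$ with $t_{n_0}\asymp\sigma$ and $L_n\asymp\theta^{-2/(d+\alpha)}$. Since $d+\alpha>5$,
\begin{equation}\label{eq:scales}
\theta/t_n\asymp(N_n\theta)^{-1}\asymp\theta^\kappa,\qquad\theta L_n^2\le C\theta^{1/5}.
\end{equation}

We realize $H$ as the sum of an operator $H_*$ and independent layers $r=n_0,\dots,n$. The $r$-th layer has Gaussian entries of variance $(1+\delta_{xy})t_r/N_r$ inside each $r$-block and vanishes elsewhere. The operator $H_*$ has the form~\eqref{eq:H} with decreased variances. Starting from $H_*$, we switch the layers on in increasing order, running the $r$-th one as a matrix Brownian motion for time $t_r$.

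Let $s\in[0,s_*]$ be the time that remains, where $s_*=\sum_{r=n_0}^nt_r\asymp\sigma$. We write $H_s$ for the current operator, so that $H_{s_*}=H_*$ and $H_0=H$. The current level is $r(s)$, and we abbreviate $N=N_{r(s)}$ and $P=P_{r(s)}$. Differentials refer to the increasing time $t=s_*-s$. Define
\[z_s=E+i\eta+sm,\qquad\eta_s=\im z_s=\eta+\varrho s,\qquad G=G_s=(H_s-z_s)^{-1}.\]
With $B$ running over the current blocks, we have
\[dH\,X\,dH=\cS[X]\,dt,\qquad\cS[X]=\frac1N\sum_B\big(\tr(1_BX)\,1_B+1_BX^T1_B\big).\]
It\^o's formula gives
\begin{equation}\label{eq:dG}
dG=-G\,dH\,G+GYG\,dt,\qquad Y=\cS[G]-m=\sum_B\Big(y_B1_B+\frac1N1_BG1_B\Big),
\end{equation}
where $y_B=N^{-1}\tr1_BG-m$.

We claim that $Y$ is small. If $r=r(s)<n$, then $N\eta_s\ge\varrho N_rt_{r+1}\ge C^{-1}L_{n_0}^{d-\alpha}$. If $r(s)=n$, then $N\eta_s\ge C^{-1}\theta^{-\kappa}$. So $N\eta_s\ge\theta^{-c}$ in both cases. Next, $H-H_s$ is independent of $H_s$ and satisfies $\ee(H-H_s)^2\le2s$. Lloyd's identity and the resolvent identity therefore give $|\ee y_B|\le C\sqrt\sigma$ on large tori. By Lemma~\ref{lem:conc}, there is $\varepsilon=\theta^c$ such that
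\[(N\eta_s)^{-1}\le\varepsilon,\qquad\pp(|y_B|>\varepsilon)=\oh(\theta^\infty),\]
uniformly in $s$ and $B$. Let $\Xi$ project onto the union of the blocks with $|y_B|>\varepsilon$. Then
\begin{equation}\label{eq:Y}
\|Y(1-\Xi)\|\le2\varepsilon,\qquad\|Y\|\le C/\theta,\qquad\EE\tr\Xi=\oh(\theta^\infty).
\end{equation}

We associate with $G_s$ the graph Laplacian $\cL=\cL_s$ given by
\begin{equation}\label{eq:L}
(\cL u)_x=\eta_s^2\sum_y|G_{xy}|^2(u_x-u_y),\qquad\langle v,\cL u\rangle=\frac{\eta_s^2}2\tr K_v^*K_u,\qquad K_u=[G,u].
\end{equation}
Write $d\cL=d\cM+\cB\,dt$ for its decomposition into martingale part and drift.

\begin{lemma}\label{lem:drift}
For every $u$ with $u=Pu$ and $\|u\|_\infty\le1$, and every level $r\ge r(s)$,
\begin{align}
\big|\langle u,\cB u\rangle+\eta_s^{-2}\|P\cL u\|^2\big|&\le C\varepsilon\eta_s^{-1}\langle u,\cL u\rangle+C\theta^{-2}\tr\Xi,\label{eq:drift}\\
\|P_r\,d\cM\,u\|^2&\le\frac C{N_rN\eta_s^2}\langle u,\cL u\rangle\,dt .\label{eq:qv}
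\end{align}
\end{lemma}

\begin{proof}
The function $u$ commutes with $dH$ and $Y$. So $K=K_u$ satisfies
\[dK=-K\,dH\,G-G\,dH\,K+(KYG+GYK)\,dt ,\]
and the drift of $\|K\|_\HS^2$ equals
\[2\re\tr K^*(KYG+GYK)+\tr K\cS[GG^*]K^*+\tr K^*\cS[G^*G]K+2\re\tr GK^*\cS[G^*K].\]
By the Ward identity, $\cS[GG^*]=\cS[G^*G]=(\varrho+\im Y)/\eta_s$. The terms containing $\varrho$ add up to $2\varrho\|K\|_\HS^2/\eta_s$. They cancel against the derivative of the factor $\eta_s^2$ in~\eqref{eq:L}. By~\eqref{eq:Y} and $\|K\|\le2/\eta_s$, the terms containing $Y$ contribute at most the right side of~\eqref{eq:drift}.

For the last term, note that
\[(G^*K)_{xx}=\eta_s^{-2}(\cL u)_x,\qquad(GK^*)_{xx}=-\eta_s^{-2}\overline{(\cL u)_x}.\]
The first part of $\cS$ therefore contributes $-2\eta_s^{-4}\|P\cL u\|^2$. The second part contributes at most $2N^{-1}\|GK^*\|_\HS\|G^*K\|_\HS\le2\varepsilon\eta_s^{-1}\|K\|_\HS^2$. Multiplying by $\eta_s^2/2$ proves~\eqref{eq:drift}.

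Now let $v$ run over the indicators of the $r$-blocks. They also commute with $dH$, so
\[\langle v,d\cM\,u\rangle=-\frac{\eta_s^2}2\tr\Big(dH\big(GK_v^*K+KK_v^*G+K_v^*KG^*+G^*KK_v^*\big)\Big).\]
We have $|\tr(dH\,X)|^2\le2N^{-1}\|X\|_\HS^2\,dt$ for any $X$. Moreover,
\[\sum_vK_vK_v^*\le2\sum_v(GvG^*+vGG^*v)\le4\eta_s^{-2},\]
and the same holds for $\sum_vK_v^*K_v$. Thus $\sum_v|\langle v,d\cM\,u\rangle|^2\le CN^{-1}\|K\|_\HS^2\,dt$, which is~\eqref{eq:qv}.
\end{proof}

The approximate equation $\dot\cL=-\eta_s^{-2}\cL P\cL$ is solved by adding resistors in series. The next lemma describes this operation.

\begin{lemma}\label{lem:series}
Let $\cL$ be a graph Laplacian on $\TT$ with symmetric nonnegative weights. Let $\cR=\sum_{r\le n}\gamma_rP_r$ with $\gamma_r\ge0$ and $\Gamma=\sum_r\gamma_r>0$. For $f=P_nf$ define
\[\cF=\cL(1+\cR\cL)^{-1},\qquad u=(1+\cR\cL)^{-1}f .\]
Then $u\in\operatorname{Ran}\cR$, $\|u\|_\infty\le\|f\|_\infty$, and $\Gamma P_n\cF f=f-P_nu$. Furthermore,
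\begin{equation}\label{eq:var}
\langle f,\cF f\rangle=\min_{w\in\operatorname{Ran}\cR}\big\{\langle w,\cL w\rangle+\langle w-f,\cR^{-1}(w-f)\rangle\big\},
\end{equation}
and the minimum is attained at $u$. In particular,
\begin{equation}\label{eq:twosided}
\langle u,\cL u\rangle+\Gamma^{-1}\|u-f\|^2\le\langle f,\cF f\rangle\le\Gamma^{-1}\|f\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $r_0$ be the lowest level with $\gamma_{r_0}>0$ and put $\Gamma_r=\sum_{l\le r}\gamma_l$. On $\operatorname{Ran}\cR=\operatorname{Ran}P_{r_0}$ we have
\[\cR^{-1}=\Gamma^{-1}+\sum_{r_0<r\le n}(\Gamma_{r-1}^{-1}-\Gamma_r^{-1})(1-P_r).\]
The equation $u+\cR\cL u=f$ is equivalent to $(P_{r_0}\cL P_{r_0}+\cR^{-1})u=\Gamma^{-1}f$, which is the Euler--Lagrange equation of~\eqref{eq:var}. The operator on the left is $\Gamma^{-1}$ plus a graph Laplacian on the set of $r_0$-blocks. The maximum principle then gives $\|u\|_\infty\le\|f\|_\infty$. The value of~\eqref{eq:var} at $u$ is $\langle u+\cR\cL u,\cL u\rangle=\langle f,\cF f\rangle$. The remaining claims follow from $P_n\cR=\Gamma P_n$, from $\cR^{-1}\ge\Gamma^{-1}$, and from the choice $w=0$.
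\end{proof}

We now define a reference network that does not depend on $\eta$. Let $\cL_*$ be the Laplacian~\eqref{eq:L} of $H_*$ at the spectral parameter $z_*=E+s_*m$, whose imaginary part is $\eta_*\asymp\sigma$. For $1/(\varrho\theta)\le\gamma\le\Lambda/(\varrho\theta)$, put
\[\cR_\gamma=\int_{t_n}^{s_*}\frac{P_{r(s)}}{(\varrho s)^2}\,ds+\gamma P_n,\qquad\cF_\gamma=\cL_*(1+\cR_\gamma\cL_*)^{-1}.\]
By~\eqref{eq:scales}, the corresponding $\Gamma$ is of order $1/\theta$.

\begin{proposition}\label{prop:compare}
Let $s_1\ge0$ satisfy $\eta_{s_1}\le\theta$, and let $\gamma=1/(\varrho\eta_{s_1})$. For every deterministic $f=P_nf$,
\[\big|\EE\langle f,\cL_{s_1}f\rangle-\EE\langle f,\cF_\gamma f\rangle\big|\le C\theta^c\,\EE\langle f,\cF_\gamma f\rangle+\oh(\theta^\infty)\|f\|_\infty^2 .\]
\end{proposition}

\begin{proof}
We may assume $\|f\|_\infty=1$. For $s_1\le s\le s_*$ let
\[\cR=\int_{s_1}^s\eta_{s'}^{-2}P_{r(s')}\,ds',\]
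and define $\cF$ and $u$ from $\cL_s$ and $\cR$ as in Lemma~\ref{lem:series}. Then $u=Pu$, $\|u\|_\infty\le1$ and $d\cR=-\eta_s^{-2}P\,dt$. It\^o's formula gives
\[d\langle f,\cF f\rangle=\langle u,d\cL\,u\rangle+\eta_s^{-2}\|P\cL u\|^2dt-\big\langle d\cM\,u,(1+\cR\cL)^{-1}\cR\;d\cM\,u\big\rangle .\]
The second term cancels the leading drift in~\eqref{eq:drift}. Since $0\le(1+\cR\cL)^{-1}\cR\le\cR$, the bound~\eqref{eq:qv} shows that the third term has modulus at most
\[\frac{C\langle u,\cL u\rangle}{N\eta_s^2}\int_{s_1}^s\frac{ds'}{N_{r(s')}\eta_{s'}^2}\,dt\le\frac{C\varepsilon^2\log(1/\theta)}{\eta_s}\langle u,\cL u\rangle\,dt .\]
Using $\langle u,\cL u\rangle\le\langle f,\cF f\rangle$ and~\eqref{eq:Y}, we find
\[\Big|\frac d{dt}\EE\langle f,\cF f\rangle\Big|\le\frac{C\varepsilon}{\eta_s}\EE\langle f,\cF f\rangle+\oh(\theta^\infty).\]
Because $\int ds/\eta_s\le C\log(1/\theta)$, Gr\"onwall's inequality shows that the values at $s=s_1$ and $s=s_*$ agree within the claimed error.

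At $s=s_1$ we have $\cF=\cL_{s_1}$. At $s=s_*$, the form $\cL_{s_*}$ agrees with $\cL_*$ up to a factor $1+\oh(\theta/\sigma)$ by~\eqref{eq:lip}. Each coefficient of $\cR$ agrees with that of $\cR_\gamma$ up to a factor $1+\oh(\theta/t_n)$. By~\eqref{eq:var}, these relative errors carry over to $\langle f,\cF f\rangle$.
\end{proof}

\section{Estimates for the Reference Network}\label{sec:network}

Put $q=5/\delta$ and fix a wave vector with
\begin{equation}\label{eq:krange}
\theta^q\le|k|\le\sqrt{\Lambda\theta}.
\end{equation}
Let $f$ be the function that equals, on each $n$-block, the value of $\chi_k$ at its first corner. Then $|f|=1$ and $\|f-\chi_k\|_\infty\le C|k|L_n\le C\theta^{1/10}$. We study
\[F(\gamma)=\EE\langle f,\cF_\gamma f\rangle .\]
In the next two proofs, $G=(H_*-z_*)^{-1}$, $u=(1+\cR_\gamma\cL_*)^{-1}f$ and $K=[G,u]$. By Lemma~\ref{lem:series}, $u$ is constant on $n_0$-blocks, and
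\begin{equation}\label{eq:Kbounds}
\|u\|_\infty\le1,\qquad\|K\|\le C\sigma^{-1},\qquad\|K\|_2^2\le C\sigma^{-2}F(\gamma).
\end{equation}
Every polynomial loss in $\sigma$ is a very small power of $\theta$, so crude bounds will suffice.

\begin{lemma}\label{lem:elliptic}
We have $C^{-1}\theta^{1/10}|k|^2\le F(\gamma)\le C\theta$.
\end{lemma}

\begin{proof}
The upper bound is~\eqref{eq:twosided}. For the lower bound, let $\Pi$ project onto the sites with $|V_x|\le1/\sigma$. Let $H^>$ be the spectral part of $H_*-V$ of modulus greater than $1/\sigma$. Then $\|\Pi(H_*-z_*-H^>)\|\le C/\sigma$, and $\|H^>\|_4=\oh(\theta^\infty)$ by the moment bound in~\eqref{eq:moments}, which also holds for $H_*-V$. From $[H_*,u]=-(H_*-z_*)K(H_*-z_*)$ and~\eqref{eq:Kbounds} we get
\[\|\Pi[H_*,u]\Pi\|_2^2\le C\sigma^{-6}F(\gamma)+\oh(\theta^\infty).\]

Two adjacent $n_0$-blocks are joined by $L_{n_0}^{d-1}$ disjoint nearest-neighbor pairs $(x,y)$. The entry $(H_*)_{xy}$ has variance at least $S(x-y)/2$. So, independently and with probability bounded below, each pair lies in the range of $\Pi$ and has $|(H_*)_{xy}|\ge C^{-1}$. The probability that no pair has this property is $\oh(\theta^\infty)$. With $\nabla_iu=u(\cdot+L_{n_0}e_i)-u$, it follows that
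\[\EE\sum_{i=1}^d\|\nabla_iu\|^2\le CN_{n_0}\sigma^{-6}F(\gamma)+\oh(\theta^\infty)\le C\theta^{-1/10}F(\gamma)+\oh(\theta^\infty).\]
In addition, $\EE\|u-f\|^2\le CF(\gamma)/\theta$ by~\eqref{eq:twosided}.

Let $\hat u=\langle\chi_k,u\rangle/|\TT|$. If $|\hat u|\ge1/2$, then $\sum_i\|\nabla_iu\|^2\ge C^{-1}|k|^2|\TT|$ by Parseval's identity. Otherwise $\|u-f\|^2\ge|\TT|/9$. Hence $F(\gamma)\ge C^{-1}\min\{\theta^{1/10}|k|^2,\theta\}-\oh(\theta^\infty)$, and~\eqref{eq:krange} completes the proof.
\end{proof}

By this lemma and~\eqref{eq:krange}, additive errors $\oh(\theta^\infty)$ can from now on be absorbed into $\theta^cF(\gamma)$. The next lemma is where the maximum principle is used to control fluctuations.

\begin{lemma}\label{lem:variance}
Let $g=\ee P_n\cF_\gamma f$. Then $\EE\|P_n\cF_\gamma f-g\|^2\le C\theta^{1+\kappa/2}F(\gamma)$.
\end{lemma}

\begin{proof}
Order the sites, and group the independent variables by assigning each entry $(H_*)_{ab}$ with $b\le a$ to $a$. Let $G'$ be the resolvent with the site $a$ removed, extended by zero. Let $\cL'$ and $\cF'$ be the corresponding operators. They do not depend on the group of $a$, so the Efron--Stein inequality~\cite[Thm.~3.1]{BLM} gives
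\begin{equation}\label{eq:ES}
\ee\|P_n\cF_\gamma f-g\|^2\le\sum_a\ee\|P_n(\cF_\gamma-\cF')f\|^2\le\frac1{N_n}\sum_a\ee\|P_n(\cF_\gamma-\cF')f\|_{\ell^1}^2 .
\end{equation}
The second step holds because the functions are constant on $n$-blocks. For $h=P_nh$,
\[\langle h,(\cF_\gamma-\cF')f\rangle=\langle v,(\cL_*-\cL')u\rangle,\qquad v=(1+\cR_\gamma\cL')^{-1}h ,\]
and $\|v\|_\infty\le\|h\|_\infty$ by Lemma~\ref{lem:series}. The $\ell^1$ norm in~\eqref{eq:ES} is therefore at most the supremum of $|\langle v,(\cL_*-\cL')u\rangle|$ over $\|v\|_\infty\le1$.

Let $w_a$ be the $a$-th column of $H_*$ without its diagonal entry. The Schur complement formula gives
\[\Delta:=G-G'=\psi\xi^T=\xi\psi^T,\qquad\psi=G\delta_a,\qquad\xi=\psi/G_{aa}=\delta_a-G'w_a .\]
By~\eqref{eq:L},
\[\langle v,(\cL_*-\cL')u\rangle=\frac{\eta_*^2}2\Big(\tr[G',v]^*[\Delta,u]+\tr[\Delta,v]^*K\Big).\]
Since $(u_a-u)\psi=K\delta_a$, we have $[\Delta,u]=(K\delta_a)\xi^T-\xi(K\delta_a)^T$. Also $[\Delta,v]=\psi(v\xi)^T-(v\xi)\psi^T$. Using $\|[G',v]\|\le2/\eta_*$, $K^T=-K$ and $\bar\psi=G^*\delta_a$, we obtain
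\[|\langle v,(\cL_*-\cL')u\rangle|\le\|\xi\|\big(2\eta_*\|K\delta_a\|+\eta_*^2\|KG^*\delta_a\|\big).\]
The norm $\|w_a\|$ has bounded moments of all orders. So the event $\|w_a\|>1/\sigma$ contributes $\oh(\theta^\infty)$ per site to~\eqref{eq:ES}, and outside this event $\|\xi\|\le C\sigma^{-2}$. Summing over $a$ and using~\eqref{eq:Kbounds} yields
\[\EE\|P_n\cF_\gamma f-g\|^2\le CN_n^{-1}\sigma^{-4}F(\gamma)+\oh(\theta^\infty).\]
Finally, $N_n^{-1}\sigma^{-4}\le C\theta^{1+\kappa/2}$ by~\eqref{eq:scales}.
\end{proof}

The reference network is not translation invariant, but $H$ is. Combining the two facts gives the basic recursion.

\begin{proposition}\label{prop:step}
Assume~\eqref{eq:krange} and $\theta/\Lambda\le\eta\le\theta$. On $\zz^d$ we have $\Phi_\eta(k)\ge C^{-1}\theta^{1/10}|k|^2$ and
\begin{equation}\label{eq:step}
\Big|\Big(\frac1{\Phi_\eta(k)}-\frac1{\varrho\eta}\Big)-\Big(\frac1{\Phi_\theta(k)}-\frac1{\varrho\theta}\Big)\Big|\le\frac{C\theta^c}{\Phi_\theta(k)} .
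\end{equation}
\end{proposition}

\begin{proof}
It suffices to work on large tori. Let $\gamma=1/(\varrho\eta)$ and $F=F(\gamma)$. The operator $\bar\cL=\ee\cL_0$ is a convolution, with $\bar\cL\chi_k=\Phi_\eta(k)\chi_k$ and $0\le\bar\cL\le2\eta/\lambda$. By~\eqref{eq:scales} and Lemma~\ref{lem:elliptic},
\[\theta\|f-\chi_k\|_\infty^2\le C\theta^{1/5}|k|^2\le C\theta^{1/10}F .\]
Proposition~\ref{prop:compare} with $s_1=0$ and the bound $F\le C\theta$ therefore imply
\begin{equation}\label{eq:PhiF}
\Phi_\eta(k)=(1+\oh(\theta^c))F,\qquad|\TT|^{-1}\|\bar\cL f\|^2\le F^2+C\theta^{1+c}F .
\end{equation}
In particular, the lower bound on $\Phi_\eta(k)$ holds.

Let $\bar\cF=P_n(\ee\cF_\gamma)P_n$, so that $g=\bar\cF f$. By Lemma~\ref{lem:series}, $0\le\bar\cF\le C\theta$ and $\|g\|_\infty\le C\theta$. The functions $f_\pm=f\pm g/\theta$ thus satisfy $\|f_\pm\|_\infty\le C$ and $\langle f_\pm,\bar\cF f_\pm\rangle\le CF|\TT|$. Applying Proposition~\ref{prop:compare} to both and subtracting, we get
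\[\big|\re\langle g,(\bar\cF-\bar\cL)f\rangle\big|\le C\theta^{1+c}F|\TT| .\]
Hence $\|g\|^2\le\|g\|\|\bar\cL f\|+C\theta^{1+c}F|\TT|$, and so $\|g\|^2\le\|\bar\cL f\|^2+C\theta^{1+c}F|\TT|$.

Differentiating the definition of $\cF_\gamma$ gives $-F'(\gamma)=\EE\|P_n\cF_\gamma f\|^2$. This is at least $F^2$ by the Cauchy--Schwarz inequality. By Lemma~\ref{lem:variance} and~\eqref{eq:PhiF}, it is at most $F^2+C\theta^{1+c}F$. Thus
\[0\le\Big(\frac1F\Big)'-1\le\frac{C\theta^{1+c}}F .\]
We integrate this from $1/(\varrho\theta)$ to $1/(\varrho\eta)$. The interval has length at most $C/\theta$, and $1/\theta\le C/F$. This proves~\eqref{eq:step} with $F$ in place of $\Phi$, and~\eqref{eq:PhiF} finishes the proof.
\end{proof}

\section{Green Function Estimates}\label{sec:green}

We first iterate Proposition~\ref{prop:step} in the infinite volume.

\begin{theorem}\label{thm:symbol}
There is a positive definite quadratic form $\Sigma(k)$, continuous in $E\in\rr$, such that $\Sigma_\eta(k)=(1+\oh(\eta^c))\Sigma(k)$ and
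\begin{equation}\label{eq:symbol}
\frac1{\Phi_\eta(k)}=\frac1{\varrho\eta}+\frac{1+\oh(\eta^c)}{\Sigma(k)}
\end{equation}
uniformly for $E\in I$ and $0<|k|^2\le\Lambda\eta$.
\end{theorem}

\begin{proof}
Take $|k|=\theta^q$ and $\theta/2\le\eta\le\theta$. By Lemma~\ref{lem:apriori} and the lower bound in Proposition~\ref{prop:step},
\[0\le\Sigma_\eta(k)-\Phi_\eta(k)\le C\theta|k|^2\le C\theta^{9/10}\Phi_\eta(k),\qquad\Phi_\eta(k)/\eta\le C\theta .\]
So~\eqref{eq:step} gives $\Sigma_\eta(k)=(1+\oh(\theta^c))\Sigma_\theta(k)$. By homogeneity this holds for all $k$. The errors are summable over dyadic values of $\theta$, so $\Sigma_\eta$ converges at the stated rate. The limit $\Sigma$ is comparable to $\Sigma_\theta$ for one fixed small $\theta$, and hence $\Sigma(k)\asymp|k|^2$ uniformly on $I$. It is continuous in $E$ because each $\Sigma_\eta$ is, by~\eqref{eq:lip}.

For $|k|\le\eta^q$, formula~\eqref{eq:symbol} now follows from Lemma~\ref{lem:apriori}. Otherwise put $\eta_1=|k|^{1/q}>\eta$ and
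\[R(\theta)=\frac1{\Phi_\theta(k)}-\frac1{\varrho\theta}.\]
The case just treated gives $R(\eta_1)=(1+\oh(\eta_1^c))/\Sigma(k)$. Condition~\eqref{eq:krange} holds for every $\theta\in[\eta,\eta_1]$, and $1/\theta\le\Lambda/|k|^2$. So~\eqref{eq:step} yields
\[|R(\theta')-R(\theta)|\le C\theta^c\big(|R(\theta)|+|k|^{-2}\big),\qquad\max\{\eta,\theta/2\}\le\theta'\le\theta .\]
Summing over dyadic steps from $\eta_1$ to $\eta$, we obtain $|R(\eta)-R(\eta_1)|\le C\eta_1^c|k|^{-2}$. Since $\eta_1\le(\Lambda\eta)^{1/(2q)}$, this proves~\eqref{eq:symbol}.
\end{proof}

We define the diffusion matrix by
\begin{equation}\label{eq:D}
k\cdot D(E)k=\frac{2\Sigma(k)}{\pi\rho(E)} .
\end{equation}
The next result removes the disorder average. Its proof uses only the end of the flow.

\begin{theorem}\label{thm:quenched}
Fix $E\in\rr$, $y\in\zz^d$ and $b>0$. If $\eta\downarrow0$ and $|k|^2=b\eta$, then $G=G(E+i\eta)$ satisfies
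\[\ee\Big|\eta(G^*\chi_kG)_{0y}-\frac{2\eta}{2\eta+k\cdot D(E)k}(\im G)_{0y}\Big|\to0 .\]
\end{theorem}

\begin{proof}
By continuity we may replace $k$ with a nearby vector such that $k/2\pi$ is dyadic. Choose $\Lambda\ge2+2b$, put $\theta=\Lambda\eta$, and define $s_1$ by $\eta_{s_1}=\theta$. For $0\le s\le s_1$ the current level is $n$. The notation $o(1)$ refers to the limit in which first the torus grows and then $\eta\downarrow0$, with $\Lambda$ fixed. Let $f$ be as in Section~\ref{sec:network}, and set
\[\varphi_s=\Big(\frac1{\varrho\eta_s}+\frac1{\Sigma(k)}\Big)^{-1},\qquad\zeta_s=P\cL_sf-\varphi_sf .\]
Note that $d\varphi=-\eta_s^{-2}\varphi^2dt$. Proposition~\ref{prop:compare}, the first relation in~\eqref{eq:PhiF} with $\eta_s$ in place of $\eta$, and~\eqref{eq:symbol} show that
\[\EE\langle f,\cL_sf\rangle=(1+o(1))\varphi_s\]
uniformly in $s$. Hence $\EE\|\zeta_s\|^2=\EE\|P\cL_sf\|^2-\varphi_s^2+o(\eta^2)$. Integrating~\eqref{eq:drift} with $u=f$, we also get
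\[\int_0^{s_1}\frac{\EE\|P\cL_sf\|^2}{\eta_s^2}\,ds=\varphi_{s_1}-\varphi_0+o(\eta)=\int_0^{s_1}\frac{\varphi_s^2}{\eta_s^2}\,ds+o(\eta).\]
Together these give
\begin{equation}\label{eq:zeta}
\int_0^{s_1}\EE\|\zeta_s\|^2\,ds=o(\eta^3).
\end{equation}

Consider $Z=Z_s=\eta_sG^*fG$. Since $(G^*fG)_{xx}=\eta_s^{-1}f_x\im G_{xx}-\eta_s^{-2}(\cL f)_x$, equation~\eqref{eq:dG} implies
\begin{equation}\label{eq:dZ}
dZ=-G^*dH\,Z-Z\,dH\,G-\eta_s^{-2}\varphi Z\,dt+G^*(X-\eta_s^{-1}\zeta)G\,dt ,
\end{equation}
where
\[X=\eta_sY^*G^*f+\eta_sfGY+\sum_B\Big((\im y_B)f1_B+\frac{\eta_s}N1_B(G^*fG)^T1_B\Big).\]
We measure errors in the seminorm $\tn{A}=\EE\sum_x|A_{x,x+y}|$, which is at most $\|A\|_1$. From $\|G\|_2^2\le1/(\lambda\eta_s)$ and~\eqref{eq:Y} we get $\|G^*XG\|_1\le C\varepsilon/\eta$. Since $\zeta$ is constant on blocks and $\ee|y_B|^2\le C$,
\[\|G^*\zeta G\|_1\le\eta_s^{-1}\EE\sum_x|\zeta_x|\im G_{xx}\le C\eta^{-1}\big(\EE\|\zeta\|^2\big)^{1/2}.\]
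By~\eqref{eq:zeta} and $s_1\le C\eta$, the time integral of the last term of~\eqref{eq:dZ} is $o(1)$.

Next let $w_x=\sup_{s\le s_1}\im(G_s)_{xx}\le1/\eta$. Because $\|Z\delta_x\|$ and $\|Z^*\delta_x\|$ are at most $\|G\delta_x\|$, the $(x,x')$ entry of the martingale part has total quadratic variation at most $Cw_xw_{x'}/(N\eta)$. By the Burkholder--Davis--Gundy inequality, its supremum has expectation at most $C\sqrt\varepsilon\,\ee(w_x+w_{x'})$. Equation~\eqref{eq:dZ} also holds for $f=1$, with $Z=\im G$ and $\varphi=\zeta=0$. In that case it gives
\[\EE\sum_xw_x\le C+C\sqrt\varepsilon\;\EE\sum_xw_x ,\]
so $\EE\sum_xw_x\le C$. The martingale part is therefore $o(1)$ in both cases. Using the integrating factor $1/\varphi$, we conclude that
\[\tn{Z_0-(\varphi_0/\varphi_{s_1})Z_{s_1}}=o(1),\qquad\tn{\im G_0-\im G_{s_1}}=o(1).\]

At $s=s_1$ we have $Z-f\im G=\theta[G^*,f]G$. With constants $C_0$ that do not depend on $\Lambda$,
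\[\big\|\theta[G^*,f]G\big\|_1\le\Big(\frac{2\EE\langle f,\cL_{s_1}f\rangle}{\lambda\theta}\Big)^{1/2}\le\frac{C_0}{\sqrt\Lambda}+o(1),\qquad\Big|\frac{\varphi_0}{\varphi_{s_1}}-\frac{2\eta}{2\eta+k\cdot D(E)k}\Big|\le\frac{C_0}\Lambda .\]
Replacing $f$ by $\chi_k$ at $s=0$ costs $C\|f-\chi_k\|_\infty=o(1)$. Altogether,
\[\tn{\eta G_0^*\chi_kG_0-\tfrac{2\eta}{2\eta+k\cdot D(E)k}\,\chi_k\im G_0}\le C_0\Lambda^{-1/2}+o(1).\]
By translation invariance, the left side is the torus version of the expectation in the theorem. Since $\Lambda$ is arbitrary, the proof is complete.
\end{proof}

\section{Proofs of the Main Results}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:pole}]
Formula~\eqref{eq:kubo} follows from Theorem~\ref{thm:symbol} and~\eqref{eq:D}. The function $x\mapsto\ee|G_{0x}|^2$ is even. By the Ward identity, the left side of~\eqref{eq:pole} therefore equals $\eta^{-1}\im m(E+i\eta)-\eta^{-2}\Phi_\eta(k)$. Since $\im m(E+i\eta)=\varrho+\oh(\eta)$, formula~\eqref{eq:symbol} shows that this is
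\[\frac{\varrho^2}{\varrho\eta+\Sigma(k)}+\oh(\eta^{c-1}).\]
The first term equals $2\varrho/(2\eta+k\cdot D(E)k)$, which is of order $1/\eta$.
\end{proof}

To pass from resolvents to fixed times, we need some regularity in $t$. Let
\[M(t)=\ee\sum_x(k\cdot x)^2|\langle\delta_x,e^{-itH}\delta_0\rangle|^2,\qquad d_k(t)=\|[e^{-itH},\chi_k]\|_2 .\]
Then $d_k(t)^2\le M(t)$ and $M(t)=\lim_{h\to0}h^{-2}d_{hk}(t)^2$. The norm $\|\cdot\|_2$ is invariant under left and right multiplication by $e^{-itH}$, because $\|X^*\|_2=\|X\|_2$. So $d_k$ is even and subadditive, and the same is true of $\sqrt M$.

\begin{proof}[Proof of Theorem~\ref{thm:msd}]
By Plancherel's theorem,
\[\int_0^\infty e^{-2\eta t}M(t)\,dt=\frac1{\pi\eta^2}\int\Sigma_\eta(k)\,dE .\]
Lemma~\ref{lem:apriori} provides an integrable majorant for $\Sigma_\eta(k)$. By Theorem~\ref{thm:symbol}, the right side is thus asymptotic to $M_\infty/(2\eta)^2$ as $\eta\downarrow0$, where
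\[M_\infty=2\int k\cdot D(E)k\,\rho(E)\,dE\in(0,\infty).\]
Karamata's Tauberian theorem~\cite[Sec.~XIII.5]{Feller} gives $\int_0^tM\sim M_\infty t^2/2$. Averaging the inequality $M(h)\le2M(\tau)+2M(\tau+h)$ over $0\le\tau\le1+h$, we obtain
\begin{equation}\label{eq:Mbound}
M(h)\le C(1+h),\qquad h\ge0 .
\end{equation}
Hence $|\sqrt{M(\tau)}-\sqrt{M(t)}|\le C\sqrt{1+\beta t}$ for $t\le\tau\le(1+\beta)t$. The mean of $M$ over this interval is asymptotic to $M_\infty(1+\beta/2)t$. Letting first $t\to\infty$ and then $\beta\downarrow0$ shows that $M(t)/t\to M_\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:clt}]
Fix $k\ne0$ and $y\in\zz^d$, and define
\[A_t(\tau)=\langle\delta_0,e^{i\tau tH}\chi_{k/\sqrt t}\,e^{-i\tau tH}\delta_y\rangle,\qquad A(\tau)=\langle\delta_0,e^{-\tau k\cdot D(H)k}\delta_y\rangle .\]
For $\nu>0$ and $\eta=\nu/(2t)$, Plancherel's theorem gives
\[\nu\int_0^\infty e^{-\nu\tau}A_t(\tau)\,d\tau=\frac\eta\pi\int\big(G^*\chi_{k/\sqrt t}\,G\big)_{0y}\,dE,\qquad G=G(E+i\eta).\]
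The quantities $\ee|\eta(G^*\chi_{k/\sqrt t}\,G)_{0y}|$ and $\ee|(\im G)_{0y}|$ are at most $\im m(E+i\eta)\le C/(1+E^2)$. By Theorem~\ref{thm:quenched} and dominated convergence, the right side differs by $o(1)$ in $L^1(\pp)$ from
\[\frac1\pi\int\frac\nu{\nu+k\cdot D(E)k}\,(\im G)_{0y}\,dE .\]
The fraction is bounded and continuous in $E$, so this integral converges to $\nu\int_0^\infty e^{-\nu\tau}A(\tau)\,d\tau$.

The exponentials $e^{-\nu\tau}$ span a dense subspace of $L^1(0,\infty)$, and $|A_t|,|A|\le1$. It follows that the average of $A_t-A$ over $[1,1+h]$ tends to zero in $L^1(\pp)$ for every $h>0$. On the other hand,~\eqref{eq:Mbound} gives
\[\ee|A_t(1+h)-A_t(1)|^2\le d_{k/\sqrt t}(ht)^2\le\frac{M(ht)}t\le C\Big(h+\frac1t\Big).\]
Since $A$ is continuous, $A_t(1)\to A(1)$ in $L^1(\pp)$. By translation invariance, the same holds for every matrix element. Approximating $\psi$ by finitely supported vectors, we obtain
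\[\sum_xe^{ik\cdot x/\sqrt t}\big|\langle\delta_x,e^{-itH}\psi\rangle\big|^2\;\longrightarrow\;\int e^{-k\cdot D(E)k}\,\mu_\psi(dE)\qquad\text{in }L^1(\pp).\]
By Fubini's theorem, this proves the claim when $g$ has an integrable Fourier transform, and hence for all $g\in C_0(\rr^d)$. The limit is a probability measure, so the claim extends to all bounded continuous $g$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} M.~Aizenman and S.~Molchanov. Localization at large disorder and at extreme energies: an elementary derivation. {\em Comm. Math. Phys.}, 157:245--278, 1993.

\bibitem{Anderson} P.~W. Anderson. Absence of diffusion in certain random lattices. {\em Phys. Rev.}, 109:1492--1505, 1958.

\bibitem{BDH} A.~Black, R.~Drogin, and F.~Hern\'andez. Self-consistent equations and quantum diffusion for the Anderson model. Preprint, arXiv:2506.06468, 2025.

\bibitem{BLM} S.~Boucheron, G.~Lugosi, and P.~Massart. {\em Concentration Inequalities}. Oxford University Press, 2013.

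\bibitem{Burkholder} D.~L. Burkholder. Distribution function inequalities for martingales. {\em Ann. Probab.}, 1:19--42, 1973.

\bibitem{DYYY} S.~Dubova, F.~Yang, H.-T. Yau, and J.~Yin. Delocalization of non-mean-field random matrices in dimensions $d\ge3$. Preprint, arXiv:2507.20274, 2025.

\bibitem{EK} L.~Erd\H{o}s and A.~Knowles. Quantum diffusion and eigenfunction delocalization in a random band matrix model. {\em Comm. Math. Phys.}, 303:509--554, 2011.

\bibitem{EKYY} L.~Erd\H{o}s, A.~Knowles, H.-T. Yau, and J.~Yin. Delocalization and diffusion profile for random band matrices. {\em Comm. Math. Phys.}, 323:367--416, 2013.

\bibitem{ESY} L.~Erd\H{o}s, M.~Salmhofer, and H.-T. Yau. Quantum diffusion for the Anderson model in the scaling limit. {\em Ann. Henri Poincar\'e}, 8:621--685, 2007.

\bibitem{FYY} J.~Fan, F.~Yang, and J.~Yin. Localization lengths of power-law random band matrices. Preprint, arXiv:2604.12248, 2026.

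\bibitem{Feller} W.~Feller. {\em An Introduction to Probability Theory and Its Applications}, volume~II. Wiley, second edition, 1971.

\bibitem{Fu} H.~Fu. Quantum diffusion and the block-size crossover in the block Anderson model. Preprint, arXiv:2611.00598, 2026.

\bibitem{FOR} Y.~V. Fyodorov, A.~Ossipov, and A.~Rodriguez. The Anderson localization transition and eigenfunction multifractality in an ensemble of ultrametric random matrices. {\em J. Stat. Mech.}, L12001, 2009.

\bibitem{GO} A.~Gloria and F.~Otto. An optimal variance estimate in stochastic homogenization of discrete elliptic equations. {\em Ann. Probab.}, 39:779--856, 2011.

\bibitem{KS} Y.~Kang and J.~Schenker. Diffusion of wave packets in a Markov random potential. {\em J. Stat. Phys.}, 134:1005--1022, 2009.

\bibitem{LLP} E.~Lenglart, D.~L\'epingle, and M.~Pratelli. Pr\'esentation unifi\'ee de certaines in\'egalit\'es de la th\'eorie des martingales. In {\em S\'eminaire de Probabilit\'es XIV}, Lecture Notes in Math. 784, pages 26--48. Springer, 1980.

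\bibitem{Levitov} L.~S. Levitov. Delocalization of vibrational modes caused by electric dipole interaction. {\em Phys. Rev. Lett.}, 64:547--550, 1990.

\bibitem{Lloyd} P.~Lloyd. Exactly solvable model of electronic states in a three-dimensional disordered Hamiltonian: non-existence of localized states. {\em J. Phys. C}, 2:1717--1725, 1969.

\bibitem{MFDQS} A.~D. Mirlin, Y.~V. Fyodorov, F.-M. Dittes, J.~Quezada, and T.~H. Seligman. Transition from localized to extended eigenstates in the ensemble of power-law random banded matrices. {\em Phys. Rev. E}, 54:3221--3230, 1996.

\bibitem{OAI} OpenAI. Absolutely continuous spectrum for weak-disorder Anderson models in dimensions at least three. Preprint, \url{github.com/openai/math}, 2026.

\bibitem{Pisier} G.~Pisier. {\em Introduction to Operator Space Theory}. Cambridge University Press, 2003.

\bibitem{Sabot} C.~Sabot. On a strange similarity between the $H^{2|2}$-model and the Anderson model with Cauchy potential. Preprint, arXiv:2611.27863, 2026.

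\bibitem{Simon} B.~Simon. Schr\"odinger operators in the twenty-first century. In {\em Mathematical Physics 2000}, pages 283--288. Imperial College Press, 2000.

\bibitem{vSW} P.~von Soosten and S.~Warzel. Delocalization and continuous spectrum for ultrametric random operators. {\em Ann. Henri Poincar\'e}, 20:2877--2898, 2019.

\bibitem{vSW2} P.~von Soosten and S.~Warzel. Non-ergodic delocalization in the Rosenzweig--Porter model. {\em Lett. Math. Phys.}, 109:905--922, 2019.

\bibitem{YY} H.-T. Yau and J.~Yin. Delocalization of one-dimensional random band matrices. Preprint, arXiv:2501.01718, 2025.

\end{thebibliography}
\end{document}
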